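\documentclass{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bdy{\partial}
\def\slk{\operatorname{sl}}
\def\dfn#1{{\em #1}}

\title[Realizing cobordisms as symplectic cobordisms]{Realizing $4$-dimensional cobordisms as symplectic cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We settle the 4-dimensional case of the Eliashberg--Murphy existence problem for symplectic cobordisms with an overtwisted concave end. Such a structure exists, in a given rational cohomology class, exactly when some surface dual to a positive multiple of that class violates the adjunction inequality. We use this to find the rational classes of the near-symplectic forms with a given zero set and canonical class. We also show that in any closed oriented 4-manifold the asymptotic minimal genus of a class of positive square is computed by near-symplectic forms, and by scalar curvature.
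\end{abstract}
\maketitle

\section{Introduction}
Above dimension four, the existence of a Liouville cobordism with an overtwisted concave end is a matter of homotopy theory. Eliashberg and Murphy \cite{EM} proved that a connected almost complex cobordism between non-empty contact manifolds can be made Liouville as soon as its negative end is overtwisted. In dimension four their theorem requires the positive end to be overtwisted as well. This leaves the question of which 4-dimensional cobordisms with an overtwisted negative end are symplectic when the positive end is tight, or empty.

Some partial answers are known. Etnyre and Honda \cite{EH} showed that an overtwisted 3-manifold is Stein cobordant to any connected contact 3-manifold, but here one does not get to choose the 4-manifold. When the positive end is empty, a construction of Gay and Kirby \cite{GK} (see also \cite{EM}) produces a symplectic form from a surface of positive square. Its first Chern class is tied to the genus of the surface.

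There are also obstructions, coming from gauge theory. For instance, it follows from work of Mrowka and Rollin \cite{MR} that $S^3\times[0,1]$ is not a Liouville cobordism from an overtwisted sphere to the standard one. We will show that there is just one obstruction, and that it can be stated in terms of embedded surfaces.

A \dfn{formal cobordism} is a compact connected almost complex 4-manifold $(W,J)$, with $\bdy W=Y_+\sqcup -Y_-$, whose complex tangencies along $Y_\pm$ are positive contact structures $\xi_\pm$. Throughout the paper $Y_+$ is connected or empty. A \dfn{test surface} is a compact, connected, oriented, properly embedded surface $\Sigma\subset W$. If $Y_+$ is empty we ask that $\Sigma$ be closed, and otherwise that $\bdy\Sigma$ be a non-empty positively transverse link in $Y_+$. Its \dfn{defect} is
\[
\delta(\Sigma)=\chi(\Sigma)+\Sigma\cdot\Sigma-\langle c_1(J),\Sigma\rangle ,
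\]
where the last two terms are computed using any trivialization of $\xi_+$ along $\bdy\Sigma$. The inequality $\delta(\Sigma)\le 0$ is the adjunction inequality. A symplectic cobordism has a \dfn{class} in $H^2(W,Y_-;\R)\cong H_2(W,Y_+;\R)$, see Section~\ref{sec:defect}. This class always vanishes on $Y_+$, and has positive square if $Y_+$ is empty.

\begin{Thm}\label{main}
Let $(W,J)$ be a formal cobordism such that some component of $(Y_-,\xi_-)$ is overtwisted. Let $a\in H^2(W,Y_-;\Q)$ vanish on $Y_+$, and assume $a^2>0$ if $Y_+$ is empty. The following are equivalent.
\begin{enumerate}
\item $J$ is realized by a symplectic cobordism structure of class $a$.
\item Some test surface dual to a positive multiple of $a$ has positive defect.
\end{enumerate}
When $a=0$ the structure in (1) may be taken to be Liouville.
\end{Thm}

For empty $Y_+$ the implication from (2) to (1) is in substance the construction of \cite{GK, EM}. What is new is the existence result for a tight positive end, and the converse in all cases.

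The defect of a rationally null-homologous surface does not depend on $J$. For such surfaces we call $\delta\le0$ the \dfn{slice-Bennequin inequality}. If $\Sigma$ is homologous to a 2-chain $S$ in $Y_+$ with the same boundary, it takes the familiar form $\slk(\bdy\Sigma,S)\le-\chi(\Sigma)$. Setting $a=0$ in Theorem~\ref{main} we obtain a criterion that involves only $W$ and $\xi_+$.

\begin{Cor}\label{liouville}
A formal cobordism with overtwisted negative end and non-empty positive end is realized by a Liouville cobordism if and only if the slice-Bennequin inequality fails in it.
\end{Cor}

Thus the example of Mrowka and Rollin is equivalent to Rudolph's inequality \cite{Rudolph} in the 4-ball. On the other hand, the right-handed trefoil has a transverse representative with $\slk=1$ and bounds a null-homologous disk in $B^4\#\C P^2$. So there is no obstruction at all once $W$ has a single $\C P^2$ summand. Hedden and Raoux \cite{HR} have conjectured that $(Y,\xi)$ is tight exactly when the slice-Bennequin inequality holds in $Y\times[0,1]$. By Corollary~\ref{liouville}, their conjecture is equivalent to the statement that no Liouville cobordism from an overtwisted to a tight contact 3-manifold is smoothly a product.

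Our main applications concern a closed, connected, oriented 4-manifold $X$. For $a\in H^2(X;\Q)$ with $a^2>0$, set
\[
x(a)=\inf\ \frac{2g(F)-2-F\cdot F}{k}\ \in[-\infty,\infty),
\]
where $k$ runs over the positive integers and $F$ over the connected embedded surfaces dual to $ka$. The quotient is unchanged when $F$ is replaced by $m$ parallel copies with their intersections resolved. So $x(a)$ is the linear term in the growth of the minimal genus $g_k$ of $ka$: if it is finite, then $2g_k-2=k^2a^2+kx(a)+o(k)$ as $k$ runs through the factorials.

In dimension three the Thurston norm is computed by taut foliations, according to Gabai \cite{Gabai}, and by scalar curvature, according to Kronheimer and Mrowka \cite{KM} (see also Stern \cite{Stern}). In dimension four gauge theory gives lower bounds for the genus \cite{Kronheimer}, but these need not be sharp. We show that both 3-dimensional theorems have counterparts for $x(a)$, with near-symplectic forms in the role of foliations. Such a form $\omega$ vanishes on a link $Z$. It has a canonical class $K_\omega\in H^2(X\setminus Z)$ and a relative class in $H^2(X,Z;\R)$, whose product we write $K_\omega\cdot\omega$ (see Section~\ref{sec:nss}).

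\begin{Thm}\label{cone}
Let $Z\neq\emptyset$ and $K$ be the zero set and canonical class of some near-symplectic form on $X$. Let $\hat a\in H^2(X,Z;\Q)$ map to a class $a\in H^2(X;\Q)$ with $a^2>0$. Then $\hat a$ is the relative class of a near-symplectic form with zero set $Z$ and canonical class $K$ if and only if $K\cdot\hat a>x(a)$.
\end{Thm}

\begin{Thm}\label{genus}
For any $a\in H^2(X;\Q)$ with $a^2>0$,
\[
x(a)=\inf_\omega\ K_\omega\cdot\omega=\inf_{(\omega,g)}\ \frac{-1}{4\sqrt2\,\pi}\int_X s_g\,|\omega|_g\,dv_g .
\]
Here $\omega$ runs over the near-symplectic forms representing $a$, $g$ runs over the metrics for which $\omega$ is self-dual, and $s_g$ is the scalar curvature. A form attaining the first infimum is symplectic.
\end{Thm}

Nothing is assumed here about Seiberg--Witten invariants. Note that the statement is asymptotic, and does not give the minimal genus of an individual class.

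\begin{Cor}\label{psc}
If $b_2^+(X)>0$ and $X$ has a metric of positive scalar curvature, then $X$ contains a connected surface $F$ with $F\cdot F>0$ and $2g(F)-2<F\cdot F$.
\end{Cor}

The existence half of Theorem~\ref{main} follows the plan that Etnyre and Fuller \cite{EF} used to construct achiral Lefschetz fibrations, a plan also present in \cite{GK}. One cuts the 4-manifold into pieces and builds the structure on each piece from handles, treating badly framed 2-handles as contact $(+1)$-surgeries. One then makes the contact structures along the cut homotopic and overtwisted, so that Eliashberg's classification matches them. For the converse we use the same matching to glue in a piece with a second concave end, which surrounds a circle. We then make Donaldson's symplectic surfaces link this circle many times.

\section{Symplectic cobordisms and the defect of a surface}\label{sec:defect}
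A \dfn{symplectic cobordism} structure on $W$ is a symplectic form $\omega$ together with primitives $\lambda_\pm$ near $Y_\pm$. We require that $\lambda_\pm$ restrict to contact forms for $\xi_\pm$, and that their Liouville fields point out of $W$ along $Y_+$ and into $W$ along $Y_-$. The structure is \dfn{Liouville} if $\lambda_\pm$ extend to a global primitive. Its class is that of the pair $(\omega,\lambda_-)$ in $H^2(W,Y_-;\R)$. It \dfn{realizes} $J$ if $J$ is homotopic, keeping the complex tangencies $\xi_\pm$, to a structure tamed by $\omega$.

Suppose the positive end of a Liouville cobordism $W'$ is contactomorphic to a component of the negative end of $W$. We can glue the two after multiplying the form on $W'$ by a small constant and inserting part of a symplectization. The primitive $\lambda_-$ then extends over $W'$.

We next collect some properties of the defect. A non-vanishing section of $\xi_+$ along $\bdy\Sigma$ gives a push-off of $\bdy \Sigma$ and, with the outward normal, a complex trivialization of $TW$. These define $\Sigma\cdot\Sigma$ and $\langle c_1(J),\Sigma\rangle$, and a change of section changes both by the same amount. The definition makes sense for disconnected surfaces too. If $J$ and $J'$ agree along $Y_+$, then
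\begin{equation}\label{changeJ}
\delta_J(\Sigma)-\delta_{J'}(\Sigma)=\langle c_1(J')-c_1(J),[\Sigma]\rangle,
\end{equation}
where the difference of Chern classes is taken in $H^2(W,Y_+)$.

Splitting $TW|_\Sigma$ into tangent and normal planes gives a second complex structure on this bundle, with relative Chern number $\chi(\Sigma)+\Sigma\cdot\Sigma$. So $\delta(\Sigma)$ is twice the obstruction to a homotopy between this structure and $J$, and in particular it is even. If $\omega$ tames $J$, then wherever $\Sigma$ is symplectic we may use its symplectic normal planes, so that $\omega$ tames both structures. Hence $\delta(\Sigma)$ depends only on a neighborhood of the set where $\Sigma$ is not symplectic, and it vanishes for symplectic surfaces.

Two operations on $\Sigma$ preserve its class in $H_2(W,Y_+)$. Adding a \dfn{tube} along an arc lowers $\delta$ by $2$. For the second, bring two components of $\bdy\Sigma$ side by side in a Darboux ball and join them by a \dfn{band} that inserts one positive crossing. This lowers $\chi$ by $1$ and raises $\Sigma\cdot\Sigma$ by $1$, so it preserves $\delta$.

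\section{Overtwisted contact structures and Weinstein handles}\label{sec:ot}
We use the classification of overtwisted structures in the following form.

\begin{Thm}[Eliashberg 1989, \cite{El}]\label{thm:el}
On a closed connected oriented 3-manifold, every oriented plane field is homotopic to an overtwisted contact structure. Every path of plane fields between two overtwisted contact structures is homotopic, with fixed ends, to a path of contact structures.
\end{Thm}

Eliashberg's theorem concerns families that are constant near an overtwisted disk. A path is reduced to this case by an isotopy that matches the two disks, together with the fact that $\pi_1(S^2)=0$.

We also need two facts about contact $(+1)$-surgery \cite{DG, DGS}. It is undone by a Legendrian surgery, so its trace, turned upside down, is a Weinstein cobordism ending at the original contact manifold. And if it is performed on a stabilization of a Legendrian knot $L$, then the result has an overtwisted disk in the surgered neighborhood of $L$.

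Here is the matching step. It is a special case of the theorem of \cite{EM}, and we include the short proof.

\begin{Lem}\label{match}
Let $(W,J)$ be a formal cobordism built from $Y_-$ with 1- and 2-handles only. If $\xi_+$ and some component of $\xi_-$ are overtwisted, then $J$ is realized by a Liouville cobordism.
\end{Lem}

\begin{proof}
Attach the 1-handles to $(Y_-,\xi_-)$ as Weinstein handles. The new boundary is connected and overtwisted. There, connected sum with the boundary of an overtwisted disk changes the invariants $(tb,r)$ of a Legendrian knot by $(1,\pm1)$, and stabilization changes them by $(-1,\pm1)$. So we can make the attaching link of the 2-handles Legendrian, with overtwisted complement, with contact framings one more than the handle framings, and with any rotation numbers of the correct parity. The rotation numbers classify the extensions of an almost complex structure over the 2-handles \cite{Gompf}. Thus $W$ has a Weinstein structure homotopic to $J$ relative to $Y_-$, and it induces an overtwisted structure $\xi'$ on $Y_+$.

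The homotopy restricts on $Y_+$ to a path of plane fields from $\xi'$ to $\xi_+$. By Theorem~\ref{thm:el} we may assume this is a path of contact structures, and by Gray's theorem it is induced by an isotopy. Extending the isotopy over a collar and applying it to the Weinstein structure finishes the proof.
\end{proof}

\section{Concave neighborhoods of surfaces}\label{sec:nbhd}
In this section a surface of positive defect is used to cut off a piece of $W$ that contains $Y_+$ and has an overtwisted concave boundary. The use of a compressing disk for this purpose comes from the closed case \cite{GK, EM}.

\begin{Prop}\label{top}
Let $\Sigma$ be a test surface in a formal cobordism $(W,J)$ with $\delta(\Sigma)=2r>0$. Assume its dual class vanishes rationally on $Y_+$, and that $\Sigma\cdot\Sigma>0$ if $Y_+$ is empty. Choose $r$ disjoint arcs in the interior of $W$ that meet $\Sigma$ exactly in their endpoints, and let $N$ be a regular neighborhood of the union of $Y_+$, $\Sigma$ and the arcs. Then $N$ is a symplectic cobordism from a connected overtwisted manifold $(Y_1,\xi_1)$ to $(Y_+,\xi_+)$, with the following properties.
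\begin{enumerate}
\item Its almost complex structure is homotopic to $J|_N$ relative to $Y_+$.
\item Gluing it to any Liouville structure on $\overline{W\setminus N}$ with positive end $(Y_1,\xi_1)$ gives a structure on $W$ whose class is dual to a positive multiple of $[\Sigma]$. If $[\Sigma]$ is rationally zero, the resulting structure is Liouville.
\end{enumerate}
\end{Prop}

\begin{proof}
Add tubes to $\Sigma$ along the arcs to get an oriented surface $\Sigma'\subset N$ with $\delta(\Sigma')=0$. The meridians $m_1,\dots,m_r$ of the tubes are independent in $H_1(\Sigma',\bdy\Sigma')$ and bound disjoint compressing disks $\Delta_i$. Let $N_0$ be a neighborhood of $Y_+\cup\Sigma'$. Then $N$ is $N_0$ with 2-handles attached, whose cores are the $\Delta_i$. We write $\sigma$ for half the squared radius in the normal disks to $\Sigma'$.

Cutting off a connection form on the normal circle bundle gives a 1-form $\beta$ on $W\setminus\Sigma'$ that vanishes near $Y_-$. The form $-d\beta/2\pi$ extends smoothly over $\Sigma'$ and represents the dual of $[\Sigma]$. After subtracting a smooth form that vanishes near $Y_-$, we may assume that $\beta$ is closed near $Y_+$, and closed everywhere if $[\Sigma]$ is rationally zero. We will construct a symplectic form on $N_0$, a constant $C>0$, and a primitive $\mu$ on $N_0\setminus\Sigma'$, such that
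\begin{equation}\label{residue}
\mu+C\beta\ \text{ extends smoothly over $\Sigma'$ and equals $\lambda_+$ near $Y_+$.}
\end{equation}

Suppose first that $Y_+$ is empty. Since $\Sigma'\cdot\Sigma'>0$, there is a connection form $\beta_1$ such that $-d\beta_1$ is a positive area form on $\Sigma'$. For any $C>0$ we set
\begin{equation}\label{closedmodel}
\mu=(\sigma-C)\beta_1 \qquad\text{on } N_0=\{\sigma\le C/2\}.
\end{equation}

Now suppose that $Y_+$ is not empty, and let $L=\bdy\Sigma'$. Choose a contact form $\alpha$ for $\xi_+$ that equals $d\varphi+\rho\,d\theta$ near $L$. Here $\varphi$ is a coordinate along $L$, $\rho$ is half the squared normal radius, and the angle $\theta$ comes from a normal framing of $\Sigma'$. On a collar $Y_+\times[-1,0]$ meeting $\Sigma'$ in $L\times[-1,0]$, let $\lambda=e^t\alpha$. Taking $\sigma=e^t\rho$ we have $\lambda=e^td\varphi+\sigma\,d\theta$ near $\Sigma'$. Extend $e^td\varphi$ to a primitive $\lambda'$ of an area form on $\Sigma'$, and extend $\lambda$ over a thin neighborhood $\Sigma'\times D^2$ as $\lambda'+\sigma\,d\theta$.

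Changing $\beta$ by an exact form, we may assume it is pulled back from $Y_+\setminus L$ on the collar, and equals $d\theta+b\,d\varphi$ near $L$ with $b$ locally constant. Extend $b\,d\varphi$ to a 1-form $\gamma$ on $\Sigma'$. Let $\beta_1$ equal $\beta$ on the collar and $d\theta+\gamma$ on $\Sigma'\times D^2$. For small $C>0$ we set
\[
\mu=\lambda-C\beta_1\qquad\text{on } N_0=(Y_+\times[-1,0])\cup\{\sigma\le C/2\}.
\]
The form $d\mu$ equals $d\lambda$ on the collar and $d\lambda-C\,d\gamma$ on $\Sigma'\times D^2$. So it is symplectic, and we can take $\lambda_+=\lambda$.

In both cases \eqref{residue} holds and $\Sigma'$ is symplectic. Let $v$ be the Liouville field of $\mu$. Evaluating $\iota_vd\mu=\mu$ on the generator of the normal rotations gives $d\sigma(v)=\sigma-C$, which is negative on $\{\sigma=C/2\}$. On the collar $dt(v)=1-Cbe^{-t}$ near $L$, and $v=\bdy_t+O(C)$ elsewhere. So after rounding the corner, $v$ points into $N_0$ along the connected manifold $Y_0=\bdy N_0\setminus Y_+$.

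The attaching circle $\tilde m_i$ of the $i^{\text{th}}$ 2-handle is a section of the torus $T_i\subset Y_0$ lying over $m_i$. The handle is framed by the direction along the tube. This is transverse to $T_i$, so the framing is the one induced by $T_i$. The restriction of $\mu$ to $T_i$ is closed and non-zero on the fibers. Add to $\beta_1$ the pullback of a closed 1-form on $\Sigma'$ supported away from the collar. This affects neither $d\mu$, nor \eqref{residue}, nor the concavity of $Y_0$. As the $m_i$ are independent, we can choose the closed form so that $\mu$ integrates to zero over every $\tilde m_i$. Then $\tilde m_i$ is isotopic in $T_i$ to a Legendrian leaf of $\mu|_{T_i}$, whose contact framing is the handle framing.

Stabilize each leaf once. The 2-handles now perform contact $(+1)$-surgery on stabilized knots. By the facts recalled in Section~\ref{sec:ot}, $\mu$ extends over them as a Liouville form, and the new concave boundary $(Y_1,\xi_1)$ is overtwisted.

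For (1), note that $N$ retracts to the union of $Y_+$, $\Sigma$ and the arcs. So the only obstruction to a homotopy lies in $H^2(N,Y_+;\Z)\cong\Z$, and it is detected by $[\Sigma']$. Twice this obstruction is the difference of the Chern classes. It vanishes by Equation~\eqref{changeJ}, since $\Sigma'$ has defect zero for both structures.

For (2), after gluing $\mu$ extends over $W\setminus\Sigma'$ and equals $\lambda_-$ near $Y_-$. We have $\omega=d(\mu+C\beta)-C\,d\beta$, so by \eqref{residue} the class is dual to $2\pi C[\Sigma]$. If $\beta$ is closed, then $\mu+C\beta$ is a global primitive extending $\lambda_\pm$.
\end{proof}

\section{Symplectic surfaces in cobordisms}\label{sec:don}
To produce surfaces we use approximately holomorphic sections. Recall that a section $s$ of a Hermitian line bundle is \dfn{$\eta$-transverse} if, wherever $|s|\le\eta$, the derivative $\nabla s$ has a right inverse of norm at most $1/\eta$.

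\begin{Thm}[Donaldson 1996, \cite{Donaldson}; Mohsen 2019, \cite{Mohsen}]\label{thm:don}
Let $(M,\omega)$ be a closed symplectic manifold with a compatible almost complex structure $J$, a Hermitian line bundle $E$ of curvature $-2\pi i\omega$, and a closed real hypersurface $Y$. There are $\eta,B>0$ such that for all large $k$ the bundle $E^{\otimes k}$ has a section $s$ satisfying, in the metric $k\omega(\cdot,J\cdot)$,
\[
|s|,\ |\nabla s|,\ |\nabla\nabla s|\le B,\qquad |\bar\bdy s|\le Bk^{-1/2},
\]
and such that both $s$ and $s|_Y$ are $\eta$-transverse.
\end{Thm}

We need the fact that the proof is local (see also \cite{Auroux}). One adds up Gaussian sections centered on a net, choosing the coefficients in a bounded number of steps by a quantitative Sard theorem in Darboux charts. The ambient manifold enters only through the following uniform bounds. In the rescaled metric, each point is the center of a Darboux chart of radius comparable to $k^{1/2}$, in which $J$ is standard at the center and has derivatives $O(k^{-1/2})$.

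A concave end is a cone, and so it looks the same at every scale. This lets us come within a bounded rescaled distance of its vertex.

\begin{Lem}\label{surfaces}
Let $(V,\omega)$ be a connected symplectic cobordism whose class $a$ is rational. Then for an unbounded set of positive integers $k$ there are test surfaces $F_k$ dual to $ka$, with $\delta(F_k)$ bounded independently of $k$.
\end{Lem}

\begin{proof}
Attach to $V$ the negative half $Y_-\times(-\infty,0]$ of the symplectization, where $\lambda_-=e^t\alpha$. It is enough to find compact surfaces in this larger manifold. Choose a compatible $J$ that is translation invariant on the end and preserves $\xi_+$ along $Y_+$. For all $k$ divisible by a suitable integer there is a Hermitian line bundle $E_k$ of curvature $-2\pi ik\omega$, trivialized over the end so that its connection there is $d-2\pi ike^t\alpha$. Its relative Chern class is $ka$. We use the metric $k\omega(\cdot,J\cdot)$.

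Let $R$ be a large constant and $k\ge2R$. Let $V_k$ be the complement of the region $\{ke^t<R\}$ in the end. For any $l$, a translation in $t$ identifies the region $\{l\le ke^t\le 2l\}$, together with its metric, almost complex structure and line bundle, with the fixed region $\{1\le e^t\le2\}$ of the symplectization carrying the form $l\,d(e^t\alpha)$. So near each of its points $V_k$ is isomorphic to part of a fixed compact manifold, with the symplectic form multiplied by a factor of at least $R$.

The chart bounds above therefore hold on $V_k$ with $R$ in place of $k$, and with constants independent of both. The construction of Theorem~\ref{thm:don} now gives sections $s_k$ of $E_k$ over $V_k$ that are bounded by $B$ in $C^2$, satisfy $|\bar\bdy s_k|\le BR^{-1/2}$, and are $\eta$-transverse both on $V_k$ and on $Y_+$. The constants $B$ and $\eta$ do not depend on $k$ or $R$.

Fix $R$ so that $BR^{-1/2}$ is much smaller than $\eta$ and $\eta^2/B$. The zero set of $s_k$ is then symplectic, with nearly complex tangent planes that make a definite angle with $Y_+$. A complex line transverse to $Y_+$ meets it in a line positively transverse to $\xi_+$. So the zero set meets $Y_+$ in a positively transverse link.

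The regions $\{ke^t\le2R\}$ are identified for all $k$. Pass to a subsequence along which the $s_k$ converge in $C^1$ on $U=\{R\le ke^t\le2R\}$, and fix a late member $s_*$ of it. Extend $s_*|_U$ over $\{ke^t\le R\}$ so that it is transverse to zero and equal to $1$ far down the end. For all later $k$, interpolate across $U$ between this extension and $s_k$ with a fixed cut-off function. If $s_*$ was chosen late enough, the zero set in $U$ stays regular and symplectic. We obtain compact surfaces $F_k'$ dual to $ka$ that all agree in $\{ke^t\le R\}$ and are symplectic elsewhere. By Section~\ref{sec:defect}, $\delta(F_k')$ is independent of $k$.

It remains to make the surfaces connected. The number of components meeting $\{ke^t\le R\}$ is bounded. Any other closed component $G$ is symplectic and disjoint from the rest of $F_k'$, so
\[
G\cdot G=G\cdot F'_k=k\int_G\omega>0 .
\]
Disjoint surfaces of positive square are independent in homology, so there are at most $b_2(V)$ of these. If $Y_+$ is not empty, add a small disk bounded by a standard transverse unknot, which has defect zero, and join all the components with boundary by bands. Finally, join the remaining components by a bounded number of tubes. The defect changes by a bounded amount.
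\end{proof}

\section{Proof of Theorem~\ref{main}}
\begin{proof}[Proof that (2) implies (1)]
Apply Proposition~\ref{top} to the given surface and any choice of arcs. After a homotopy of $J$ relative to $\bdy W$, we may assume that $J$ is tamed on $N$ and that $W_1=\overline{W\setminus N}$ is a formal cobordism from $(Y_-,\xi_-)$ to the overtwisted manifold $(Y_1,\xi_1)$. It suffices to realize $J|_{W_1}$ by a Liouville structure. Part (2) of the proposition and a rescaling then give the class $a$, and give a Liouville structure if $a=0$. At this point we could quote \cite{EM}, but a second cut does the job directly.

Build $W_1$ downwards from $Y_1$ using handles of index $1$, $2$ and $3$, and let $r\ge1$ be the number of 1-handles. The boundary of an overtwisted disk has a transverse push-off with $\slk=1$. Banding together $r$ of these gives a transverse unknot in $Y_1$ with $\slk=2r-1$. Push its spanning disk into a collar of $Y_1$. The result is a null-homologous disk $D$ with $\delta(D)=2r$.

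Choose $r$ arcs with endpoints on $D$, one running once through each 1-handle, and otherwise lying in the collar away from the ball swept out by $D$. Apply Proposition~\ref{top} to $D$ and these arcs. The resulting neighborhood $N'$ consists of the collar, all the 1-handles, and a trivial 2-handle with core $D$. So $W_1$ is obtained from $N'$ by adding a 3-handle that cancels this 2-handle, and then the remaining 2- and 3-handles. In other words $W_2=\overline{W_1\setminus N'}$ is built from $Y_-$ with 1- and 2-handles.

After another homotopy of $J$, the manifold $W_2$ is a formal cobordism with overtwisted positive end. Lemma~\ref{match} makes it Liouville, and then part (2) of Proposition~\ref{top} makes $W_1$ Liouville.
\end{proof}

Lemma~\ref{surfaces} applied to $W$ itself only gives surfaces of bounded defect. To make the defect positive we must use the overtwisted end.

\begin{proof}[Proof that (1) implies (2)]
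Let $\omega$ realize $J$ with class $a$, and let $(Y,\xi)$ be an overtwisted component of $Y_-$. By Theorem~\ref{thm:el} there is a contact structure $\zeta$ on $S^1\times S^2$ whose Chern class evaluates to $2$ on $S^2$. Attach a Weinstein 2-handle along a Legendrian knot isotopic to $S^1\times\{pt\}$. This gives a cobordism to some $(S^3,\zeta')$, diffeomorphic to the complement of a neighborhood of a circle $Z$ in $B^4$. By first summing $\zeta$ with a suitable overtwisted sphere, away from the knot, we arrange that $\zeta'$ is homotopic to the standard plane field.

Join this cobordism to $Y\times[0,1]$ by a Weinstein 1-handle. The new positive end $(Y,\xi\#\zeta')$ is overtwisted and homotopic to $(Y,\xi)$. By Theorem~\ref{thm:el} the two are isotopic, so we can glue this Liouville cobordism to the bottom of $W$. Call the result $V$, and let $J'$ be a tamed almost complex structure on it, which we may assume equals $J$ on $W$.

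Smoothly $V=W^+\setminus\nu Z$, where $W^+\cong W$ is $W$ with a collar added along $Y$, and the circle $Z$ bounds a disk $A$ in this collar. Extend $J$ over the collar as a product. We have
\[
H^2(V,W)\cong H^3(W^+,V)\cong\Z ,
\]
by evaluation on a sphere linking $Z$, and this group is generated by the dual of $A$. On that sphere $c_1(J')$ evaluates to $\pm2$ and $c_1(J)$ to $0$. So with a suitable orientation of $A$, Equation~\eqref{changeJ} gives
\begin{equation}\label{link}
\delta_J(F)=\delta_{J'}(F)+2\,F\cdot A
\end{equation}
for every test surface $F$ in $V$.

The class of $V$ lies in $H^2(W^+,Y_-\cup\nu Z;\R)$. It maps to $a$ in $H^2(W^+,Y_-;\R)$, and it vanishes on $A$ because the added piece is Liouville. Now change the primitive near $S^1\times S^2$ by a small multiple of the closed form $d\varphi$ from the $S^1$ factor. This end remains concave, and the homotopy class of $J'$ is unchanged. The new class $a_\epsilon$ still maps to $a$, and we can arrange that its value on $A$ is a small rational number $\epsilon>0$. These two conditions determine $a_\epsilon$, so it is rational.

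Lemma~\ref{surfaces} gives test surfaces $F_k\subset V$ dual to $ka_\epsilon$ with $\delta_{J'}(F_k)$ bounded. In $W^+$ they are dual to $ka$, and $F_k\cdot A=k\epsilon$. By Equation~\eqref{link}, $\delta_J(F_k)=2k\epsilon+O(1)$, which is positive for large $k$.
\end{proof}

\section{Near-symplectic forms, minimal genus and scalar curvature}\label{sec:nss}
A closed 2-form $\omega$ on $X$ is \dfn{near-symplectic} if, for some metric, it is self-dual and transverse to zero as a section of $\Lambda^2_+$. It is symplectic away from its zero set $Z$, which is a link. Such forms exist for generic metrics when $b_2^+(X)>0$ \cite{Honda2}, and one may always arrange that $Z\ne\emptyset$ \cite{Perutz}. We let $K_\omega=-c_1(J)$ for a tamed $J$ on $X\setminus Z$. On a small sphere linking $Z$ the map $\omega/|\omega|$ has degree $\pm1$, so $K_\omega$ evaluates to $\pm2$ there. The relative class of $\omega$ is given by integration over 2-chains with boundary in $Z$.

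We need Honda's normal form \cite{Honda1} (see also \cite{Perutz}). After adding to $\omega$ the differential of a 1-form that is supported near $Z$ and vanishes along $Z$, we may assume $\omega$ agrees near each circle with one of two standard models. Then $Z$ has a tubular neighborhood $\nu Z$ on which $\omega$ has a primitive that vanishes along $Z$ and makes $\bdy\nu Z$ convex. This modification changes neither $K_\omega$ nor the relative class.

Thus $W=X\setminus\nu Z$ is a symplectic cobordism with empty positive end, and its class is the relative class of $\omega$. Its negative end is overtwisted, since the Euler class of a tight structure vanishes on spheres. Conversely, we can glue a small multiple of the form on $\nu Z$ to any symplectic cobordism structure on $W$ with this negative end. The result is a near-symplectic form whose relative class is the class of the cobordism.

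\begin{proof}[Proof of Theorem~\ref{cone}]
By these remarks and Theorem~\ref{main}, the class $\hat a$ is realized if and only if some connected $F\subset X\setminus Z$, dual to a positive multiple $k\hat a$, has positive defect. Passing to parallel copies we may take $k$ to be an integer. The defect is
\begin{equation}\label{nsdefect}
\delta(F)=k\,K\cdot\hat a-\bigl(2g(F)-2-F\cdot F\bigr).
\end{equation}
If this is positive then $K\cdot\hat a>x(a)$.

Conversely, if $K\cdot\hat a>x(a)$, choose $F\subset X\setminus Z$ dual in $X$ to $ka$ for which the right side of \eqref{nsdefect} is positive. In $H_2(X\setminus Z;\Q)$ its class differs from the dual of $k\hat a$ by a combination of spheres linking $Z$. After passing to parallel copies the coefficients are integers. Connected sums with linking spheres now correct the class without changing the genus or the square.
\end{proof}

Scalar curvature enters through Blair's formula \cite{Blair}. Its use for self-dual harmonic forms with zeros follows LeBrun \cite{LeBrun}.

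\begin{Lem}\label{blair}
Let $\omega$ be near-symplectic and self-dual for $g$. On $X\setminus Z$ put $u^2=|\omega|_g/\sqrt2$ and $\hat g=u^2g$. Then
\[
-4\pi\,K_\omega\cdot\omega=\frac1{\sqrt2}\int_X s_g|\omega|_g\,dv_g+6\int_{X\setminus Z}|du|_g^2\,dv_g+\frac12\int_{X\setminus Z}|\hat\nabla\omega|^2_{\hat g}\,dv_{\hat g}.
\]
\end{Lem}

\begin{proof}
The pair $(\hat g,\omega)$ is almost K\"ahler on $X\setminus Z$. Let $\varrho$ be the Ricci form of its Chern connection, which represents $-2\pi K_\omega$. The pointwise form of Blair's formula is
\[
2\varrho\wedge\omega=\bigl(s_{\hat g}+\tfrac12|\hat\nabla\omega|_{\hat g}^2\bigr)\,dv_{\hat g},
\]
and $s_{\hat g}\,dv_{\hat g}=(s_gu^2+6u\,d^*du)\,dv_g$. Integrate over the points at distance at least $\epsilon$ from $Z$.

The boundary of this region has area $O(\epsilon^2)$. By transversality $|\omega|$ is comparable to $\epsilon$ there, so that $u\,du=O(1)$ and $\varrho=O(\epsilon^{-2})$. Near $Z$ the radial primitive $\lambda$ of $\omega$ vanishes to second order, and the relative class is represented by $\omega-d(f\lambda)$ for a cut-off function $f$. The integral of $\varrho\wedge d(f\lambda)$ and the boundary term from $u\,d^*du$ are thus both $O(\epsilon^2)$. Letting $\epsilon\to0$ gives the identity.
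\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
Let $\omega$ be a near-symplectic form representing $a$. If it is symplectic, Lemma~\ref{surfaces} applied to $X$ gives $x(a)\le K_\omega\cdot\omega$. Otherwise we can add to $\omega$ small multiples of the forms $d(f\,d\varphi)$, where $\varphi$ is a coordinate along a component of $Z$ and $f$ is a cut-off function equal to $1$ near it. This moves the relative class to any nearby lift of $a$. We may choose a rational lift on which $K_\omega$ is no larger, so Theorem~\ref{cone} gives $x(a)<K_\omega\cdot\omega$. Together with Lemma~\ref{blair} we have, in all cases,
\[
x(a)\le K_\omega\cdot\omega\le\frac{-1}{4\sqrt2\,\pi}\int_X s_g|\omega|_g\,dv_g ,
\]
and the first inequality is strict unless $\omega$ is symplectic. It remains to bring the right side down to $x(a)$.

Fix a near-symplectic form with $Z\neq\emptyset$, in normal form, with canonical class $K$. Let $F\subset X\setminus\nu Z$ be a connected surface dual in $X$ to $ka$. Its defect is even, and summing with a linking sphere changes it by $\pm2$. So we may assume $\delta(F)=2$ without changing the genus. Apply the construction in the proof of Theorem~\ref{main} to $F$, with $2\pi C=1/k$, and glue $\nu Z$ back in. We get a near-symplectic form $\omega$ representing $a$, and by Equation~\eqref{nsdefect}
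\begin{equation}\label{close}
K\cdot\omega=\frac{2g(F)-2-F\cdot F}{k}+\frac2k .
\end{equation}
Passing to parallel copies beforehand makes $k$ as large as we like. So the infimum of these numbers is $x(a)$.

Write $X=N_0\cup X_0$, where $N_0=\{\sigma\le C/2\}$ is the disk bundle of \eqref{closedmodel}. Let $g'$ be a metric on its base with area form $-d\beta_1$. Choose a positive function $h$ on $(0,C)$ that equals $2\sigma$ near $0$ and $2(C-\sigma)$ for $\sigma\ge C/3$. Then
\[
g=(C-\sigma)\,g'+h(\sigma)^{-1}d\sigma^2+h(\sigma)\,\beta_1^2
\]
is a K\"ahler metric on the open disk bundle $\{\sigma<C\}$, with K\"ahler form $d\mu$. Extend $g|_{N_0}$ over $X_0$ so that $\omega$ is self-dual.

For $0<\tau\le1$, the map that multiplies $C-\sigma$ by $\tau$ multiplies both $\mu$ and $g$ by $\tau$ near $\bdy N_0$. We can therefore glue $(X_0,\tau\omega,\tau g)$ to the larger disk bundle $\{\sigma\le C-\tau C/2\}$ to get a pair $(\omega_\tau,g_\tau)$ on $X$. The primitive $\mu$ still extends over $X_0$ and vanishes along $Z$. So the computation in Proposition~\ref{top} shows that $\omega_\tau$ has the same relative class as $\omega$.

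The last two integrands in Lemma~\ref{blair} vanish on the K\"ahler part, and their integrals over $X_0$ scale by $\tau$. Hence
\[
\frac{-1}{4\sqrt2\,\pi}\int_X s_{g_\tau}|\omega_\tau|_{g_\tau}\,dv_{g_\tau}=K\cdot\omega+O(\tau).
\]
With Equation~\eqref{close} this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{psc}]
Positive scalar curvature is an open condition, so by \cite{Honda2} we may assume the metric has a self-dual near-symplectic form $\omega$. Every class in $H^2(X;\R)$ is represented by a form vanishing near $Z$. Adding a small such form to $\omega$ makes its class $a$ rational. A small change of the metric away from $Z$ makes $\omega$ self-dual again and keeps the scalar curvature positive. Now $a^2>0$, and Theorem~\ref{genus} gives $x(a)<0$. The surface exists by the definition of $x(a)$.
\end{proof}

\end{document}
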